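\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\tu}{\tilde{u}}
\newcommand{\tc}{\tilde{c}}
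\DeclareMathOperator{\sech}{sech}
\begin{document}
\title[Line solitary waves of generalized KP-II]
{Stability of line solitary waves for\\ the generalized KP-II equation in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the line solitary waves of the generalized KP-II equation with a
power nonlinearity of degree $p\ge2$ are spectrally stable at every transverse
wave number if and only if $p\le3$. For $2\le p<7/3$ we prove that they are
nonlinearly stable, up to modulation of the crest, under arbitrary small
perturbations in $L^2(\R^2)$. For $7/3\le p<3$ the same holds as long as the
solution stays bounded. The proofs use no integrability.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
The generalized KP-II equation
\begin{equation}\label{eq:gKP}
\pd_x\bigl(\pd_tu+\pd_x^3u+\pd_xf(u)\bigr)+\pd_y^2u=0\,,
\qquad t>0,\ (x,y)\in\R^2,
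\end{equation}
describes long waves with slow transverse variation in a medium with negative
dispersion. Our main example is $f(u)=|u|^{p-1}u$ with $p\ge2$. The choice
$f(u)=u^2$ gives the integrable KP-II equation of \cite{KP}.
Equation~\eqref{eq:gKP} has the line solitary waves $\varphi_c(x-ct)$, where
$$\varphi_c(x)=\Bigl(\frac{p+1}{2}\,c\Bigr)^{1/(p-1)}
\sech^{2/(p-1)}\Bigl(\frac{p-1}{2}\sqrt{c}\,x\Bigr)\,,\qquad c>0\,.$$
As solutions of the generalized KdV equation they are stable for $p<5$
(see \cite{We}, and \cite{PW2,MM} for asymptotic stability).

For the KP-II equation, transverse spectral stability was studied in
\cite{APS}, and $L^2$-stability on the cylinder was proved in \cite{MT}.
Mizumachi \cite{Mi1} proved stability in $\R^2$ for exponentially localized
perturbations, and showed that the phase must be allowed to depend on $y$.
He later admitted polynomially localized perturbations and perturbations in
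$H^1\cap\pd_xL^2$ (\cite{Mi2}). Pompili \cite{Po} obtained a codimension one
result at $L^2$ regularity in a weighted space.

The goal set in \cite{Mi1} is $L^2(\R^2)$-stability for non-integrable
equations such as \eqref{eq:gKP}. The first obstacle is linear. The Hamiltonian
is strongly indefinite, and the spectral information used in \cite{Mi1} comes
from the Miura transformation. To our knowledge, the stability results for
other models that cover all wave numbers, such as \cite{MS,GLP,RS,Ya}, either
assume spectral stability or treat small waves by perturbation from KP-II.
For a pure power all amplitudes are equivalent by scaling, so there is no such
regime. Moreover, Kataoka, Tsutahara and Negoro \cite{KTN,KT} found by
asymptotic expansions and numerics that some line solitary waves of
\eqref{eq:gKP} are unstable to long transverse waves.

Our first result locates the threshold. Let $L^2_\alpha=L^2(\R;e^{2\alpha x}dx)$
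and $\pd_x^{-1}v=-\int_x^\infty v$. Linear perturbations of the form
$e^{i\eta y}v(t,x-c_0t)$ obey $\pd_tv=\mL(\eta)v$, where
$$\mL(\eta)=\pd_x\bigl(-\pd_x^2+c_0-p\varphi_{c_0}^{p-1}\bigr)+\eta^2\pd_x^{-1}\,.$$

\begin{theorem}\label{thm:spec}
Let $p\ge2$, $c_0>0$ and $0<\alpha<\sqrt{c_0}$, and consider $\mL(\eta)$ on
$L^2_\alpha$.
\begin{enumerate}
\item If $p\le3$, the spectrum of $\mL(\eta)$ lies in $\{\Re\lambda<0\}$ for
every $\eta\in\R\setminus\{0\}$, and that of $\mL(0)$ lies in
$\{\Re\lambda<0\}\cup\{0\}$.
\item If $p>3$, then for every small $\eta\ne0$ there is an eigenvalue with
$\Re\lambda>0$ whose eigenfunction decays exponentially as $x\to\pm\infty$.
\end{enumerate}
\end{theorem}

Part (2) makes the long wave mechanism of \cite{KTN,KT} rigorous. The main
point is (1).

For the nonlinear problem we fix $c_0$ and assume:
\begin{itemize}
\item[(F)] $f'$ is locally Lipschitz, $f(u)=u^p$ on an interval $[0,u_*]$ with
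$u_*>\varphi_{c_0}(0)$, and $|f''(u)|\lesssim(1+|u|)^{q-2}$ for some
$q\in[2,7/3)$.
\end{itemize}
The exponent $7/3$ is the $L^2$-critical one. No $L^2$ well-posedness theory is
available under (F), so we work with weak solutions that satisfy the local
energy inequality. Put $\Phi=\varphi_{c_0}(x-c_0t)$, $\tu=u-\Phi$ and
$$N(\varphi,v)=f(\varphi+v)-f(\varphi)-f'(\varphi)v\,,\qquad
G(\varphi,v)=\int_0^vsf'(\varphi+s)\,ds\,.$$
We call $u$ a \emph{solution} on $[0,t_1]$ if $\tu$ is weakly continuous in
$L^2(\R^2)$ and there is a function $w$ with the following three properties.
First, $\int_0^{t_1}\int_{|x-x_0|<1}(\tu_x^2+w^2)\,dxdydt$ is bounded in
$x_0\in\R$. Second,
\begin{equation}\label{eq:system}
u_t+\pd_x(u_{xx}+f(u))+w_y=0\,,\qquad w_x=u_y
\end{equation}
in the sense of distributions. Third, for all $t\le t_1$,
\begin{multline}\label{eq:LEI}
\Bigl[\int\chi\tu^2\Bigr]_0^t+\int_0^t\!\!\int\chi_x(3\tu_x^2+w^2)\\
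\le\int_0^t\!\!\int\bigl\{(\chi_t+\chi_{xxx})\tu^2+2\chi_y\tu w
+2\chi_xG(\Phi,\tu)-2\chi\Phi_xN(\Phi,\tu)\bigr\}
\end{multline}
whenever $\chi=a(x-X(t,y))$, where $X$ is bounded and Lipschitz and $a\ge0$ is
smooth and nondecreasing with exponentially decaying derivatives. Smooth
solutions with $w\in L^2$ satisfy \eqref{eq:LEI} with equality.

\begin{theorem}\label{thm:main}
Let $2\le p<3$ and $c_0>0$, and assume \textup{(F)}. There are positive
constants $\eps_0$, $\kappa$ and $C$ with the following property. If
$\eps:=\|u_0-\varphi_{c_0}\|_{L^2(\R^2)}<\eps_0$, then \eqref{eq:gKP} has a
solution on $[0,\infty)$ with $u(0)=u_0$. For every solution on an interval
$[0,t_1]$ with $u(0)=u_0$, there are $C^1$-functions $c(t,y)$ and $X(t,y)$ such
that $v(t,z,y)=u(t,z+X(t,y),y)-\varphi_{c(t,y)}(z)$ satisfies
\begin{gather}
\label{eq:OS}
\sup_{t\le t_1}\bigl(\|v\|_{L^2(\R^2)}+\|c-c_0\|_{L^2}+\|X_y\|_{L^2}
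+\|X_t-c\|_{L^2}\bigr)\le C\eps\,,\\
\label{eq:AS}
\int_0^{t_1}\Bigl(\int_{\R^2}e^{-\kappa|z|}(v^2+v_z^2)\,dzdy
+\|c_y\|_{L^2}^2+\|X_{yy}\|_{L^2}^2\Bigr)dt\le C\eps^2\,.
\end{gather}
For a global solution we may take $t_1=\infty$, and then
$\sup_y(|c-c_0|+|X_y|)\to0$ as $t\to\infty$.
\end{theorem}

\begin{corollary}
Let $f(u)=|u|^{p-1}u$. If $2\le p<7/3$, the conclusion of
Theorem~\ref{thm:main} holds. If $7/3\le p<3$ and $u_*>\varphi_{c_0}(0)$, then
\eqref{eq:OS} and \eqref{eq:AS} hold for every solution with $|u|\le u_*$ on
$[0,t_1]\times\R^2$ and $\eps<\eps_0$, where $\eps_0$ and $C$ depend on $u_*$
but not on $t_1$.
\end{corollary}
The second case follows by modifying $f$ outside $[-u_*,u_*]$.

\begin{remark}
We do not prove uniqueness of solutions, nor the bound $|u|\le u_*$ for pure
powers $p\ge7/3$. Nonlinear stability at $p=3$, where the damping of long
transverse waves degenerates (see \eqref{eq:lambda}), is left open, and so is
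the range $1<p<2$.
\end{remark}

Theorem~\ref{thm:spec} rests on one observation. Since $\varphi_c$ is even, the
Evans function (see \cite{PW1}) can be computed at $x=0$ from a solution on the
half line, and on the imaginary axis its imaginary part is a product of two
real factors. The first factor never vanishes, by a half line version of
Martel's virial identity \cite{Ma}. The second has the sign of $p-3$ for long
waves. Three estimates on the half line then show that the Evans function has
no imaginary zero other than $(\lambda,\eta)=(0,0)$.

For Theorem~\ref{thm:main} we use the virial identity of de Bouard and Martel
\cite{dBM} on a large scale and close it by a linear estimate near the crest,
in the spirit of \cite{KMM}. The critical quadratic terms of the modulation
equations are handled by an entropy identity, which plays the role of the
monotonicity formula in \cite{Mi2}.

The paper is organized as follows. Section~\ref{sec:modes} introduces the Evans
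function and the resonant modes, and Section~\ref{sec:thm1} proves
Theorem~\ref{thm:spec}. Section~\ref{sec:semigroup} contains the semigroup
estimate. We decompose the solution in Section~\ref{sec:decomp}, derive a
priori estimates in Section~\ref{sec:apriori} and prove Theorem~\ref{thm:main}
in Section~\ref{sec:thm2}. Local solutions are constructed in
Appendix~\ref{ap:exist}.

Throughout, $m=2/(p-1)$. After scaling and dividing $u$ by a constant, we may
assume that $c_0=m^2$ and that $u^p$ is replaced by $m(m+1)u^p$. Then
$\varphi:=\varphi_{c_0}=\sech^mx$. We write
$$T=\tanh x\,,\quad S=\sech^2x\,,\quad U=m^2-(m+1)(m+2)S\,,\quad L=-\pd_x^2+U\,,$$
so that $\mL(\eta)=\pd_xL+\eta^2\pd_x^{-1}$. The range $2\le p\le3$ is
$1\le m\le2$. We put $P(c)=\frac12\int_\R\varphi_c^2$, $P_0=P(c_0)$,
$P_1=P'(c_0)$ and $\dot\varphi_c=\pd_c\varphi_c$. The symbol $\|\cdot\|$ is the
$L^2$-norm, and $\la v_1,v_2\ra=\int_\R v_1v_2\,dx$.

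\section{Resonant modes of the linearized operator}\label{sec:modes}
In this section and the next, integrals without limits are taken over
$(0,\infty)$.

\subsection{The Evans function}
Let $\mL_0(\eta)$ be $\mL(\eta)$ with $U$ replaced by $m^2$. Its symbol
$\lambda_0(\mu)=m^2\mu-\mu^3+\eta^2/\mu$ satisfies
\begin{equation}\label{eq:symbol}
\Re\lambda_0(-\alpha+i\xi)
=-\alpha\Bigl(m^2-\alpha^2+3\xi^2+\frac{\eta^2}{\alpha^2+\xi^2}\Bigr)\,.
\end{equation}
Hence in $\Omega=\{\Re\lambda>-\alpha(m^2-\alpha^2)\}$ the spectrum of
$\mL(\eta)$ consists of isolated eigenvalues. Also
$(\lambda-\mL_0(\eta))^{-1}\pd_x\to0$ in norm as $|\lambda|+|\eta|\to\infty$
with $\Re\lambda\ge0$. So the eigenvalues with $\Re\lambda\ge0$ satisfy
\begin{equation}\label{eq:compact}
|\lambda|+|\eta|\le C\,.
\end{equation}

For $\lambda\in\Omega$, the equation $\lambda_0(\mu)=\lambda$ has exactly one
root $\mu_1$ with $\Re\mu_1\le-\alpha$. Letting $\alpha$ range over $(0,m]$ in
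\eqref{eq:symbol}, we see that $\Re\mu_1<-m$ if $\Re\lambda\ge0$ and
$(\lambda,\eta)\ne(0,0)$. By standard ODE theory (see \cite{PW1}), the equation
\begin{equation}\label{eq:h}
Lh'=\lambda h-\eta^2\psi\,,\qquad\psi=\pd_x^{-1}h
\end{equation}
has a solution $h\sim e^{\mu_1x}$ as $x\to\infty$ that is analytic in
$(\lambda,\eta^2)$. Every solution in $L^2_\alpha(0,\infty)$ is a multiple of
$h$. The function $\zeta=-(h'+mTh)$ satisfies
\begin{equation}\label{eq:zeta}
\mR\zeta:=\zeta''-mT\zeta'+(m+2)S\zeta=\lambda h-\eta^2\psi\,.
\end{equation}
Let
$$D(\lambda,\eta)=\Bigl(\frac\lambda2h^2-\eta^2\psi h-h'h''\Bigr)\Big|_{x=0}\,.$$

\begin{lemma}
A point $\lambda\in\Omega$ is an eigenvalue of $\mL(\eta)$ if and only if
$D(\lambda,\eta)=0$.
\end{lemma}
\begin{proof}
An eigenfunction is a multiple of $h'$, so $\lambda$ is an eigenvalue exactly
when $h\in L^2_\alpha(-\infty,0)$. The function $h$ solves
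$h''''-(Uh')'+\lambda h'-\eta^2h=0$, and $k(x)=h(-x)$ solves the transposed
equation. Hence
$$k(h_1'''-Uh_1')-k'h_1''+k''h_1'-(k'''-Uk')h_1+\lambda kh_1$$
is independent of $x$ for every solution $h_1$ of the former. This is a nonzero
linear functional on the four-dimensional space of solutions. It vanishes on
the three-dimensional subspace of solutions in $L^2_\alpha(-\infty,0)$, which is
therefore its kernel. For $h_1=h$ its value at $x=0$ is $-2D$ by \eqref{eq:h}.
\end{proof}

\begin{lemma}\label{lem:id}
Let $\lambda=i\omega$ with $\omega\in\R$ and $(\omega,\eta)\ne(0,0)$. Put
$\rho=|h|^2$, $J=\Im(\bar h'h)$ and $K=\Im(\bar h\psi)$. Then
\begin{gather}
\label{eq:rho}
\rho''-U\rho-\int_x^\infty U'\rho=3|h'|^2+\eta^2|\psi|^2\,,\\
\label{eq:K}
K''-UK-\int_x^\infty U'K=2J+\frac\omega2|\psi|^2\,,\\
\label{eq:flux}
|h''|^2-U|h'|^2+\eta^2\rho-2\eta^2\Re(\bar\psi h')-2\omega J
=\int_x^\infty U'|h'|^2\,,\\
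\label{eq:J}
\Im(\bar h'h'')=\eta^2K-\frac\omega2\rho\,,\qquad
J''-UJ=\frac32\omega\rho-2\eta^2K\,.
\end{gather}
Moreover,
\begin{equation}\label{eq:virial0}
\rho'(0)=-\int S\bigl(3|\zeta|^2+\eta^2|\psi|^2\bigr)<0\,.
\end{equation}
In particular we can normalize $h(0)=1$, and then
\begin{equation}\label{eq:factor}
\Im D(i\omega,\eta)=\rho'(0)J'(0)\,.
\end{equation}
\end{lemma}
\begin{proof}
To check \eqref{eq:rho}--\eqref{eq:flux} and the first identity in
\eqref{eq:J}, differentiate and use $h'''=Uh'-i\omega h+\eta^2\psi$. Both sides
vanish at $x=\infty$. The second identity in \eqref{eq:J} follows from the
first and $J''=\Im(\bar h'''h)-\Im(\bar h'h'')$.

If $a(0)=0$, multiplying \eqref{eq:rho} by $a'$ gives
\begin{equation}\label{eq:weight}
\int a'\bigl(3|h'|^2+\eta^2|\psi|^2\bigr)+\int\bigl((aU)'-a'''\bigr)\rho
=a''(0)\rho(0)-a'(0)\rho'(0)\,.
\end{equation}
For $a=T$ we have $(aU)'-a'''=3m^2ST^2-3m(ST)'$, so the left side is the
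integral in \eqref{eq:virial0}. It vanishes only if $\eta=0$ and $\zeta\equiv0$,
which forces $\omega=0$ by \eqref{eq:zeta}. Finally, \eqref{eq:J} gives
$\Im D=-\Im(\bar h'h''+h'h'')=-2\Re h'\,\Im h''$ at $x=0$, which is
\eqref{eq:factor}.
\end{proof}

\subsection{Long transverse waves}
At $(\lambda,\eta)=(0,0)$ the function $h$ is a multiple of $\varphi$, so we can
normalize $h(0)=1$ near this point as well.

\begin{lemma}\label{lem:long}
There are $d_1,d_2>0$ such that near $(0,0)$,
$$D=P_0\Bigl(\eta^2+\frac{2m-1}{4m^2}\lambda^2\Bigr)
+(m-1)\lambda(d_2\eta^2-d_1\lambda^2)+O(|\lambda|^4+\eta^4)\,.$$
\end{lemma}
\begin{proof}
Multiply \eqref{eq:h} by $\varphi'$ and integrate. Since $L\varphi'=0$ and
$\int\varphi\zeta=1+2\int\varphi'h$, the result can be written as
$$D=-\zeta(0)\zeta'(0)+\frac\lambda2\int\varphi\zeta+\eta^2\int\varphi h\,.$$
Let $\Psi=\int_x^\infty\varphi$. The decaying solution of $\mR\zeta_0=\varphi$
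is $\zeta_0=(\varphi-(m-1)T\Psi)/(2m)$, and
$\zeta=\lambda\zeta_0+O(|\lambda|^2+\eta^2)$. Together with
$m\int T\varphi\Psi=\Psi(0)-P_0$, this gives the quadratic terms.

The Taylor coefficients of $D$ are real, so the cubic terms are determined by
\eqref{eq:factor}. To leading order,
$J'(0)=\Im\zeta'(0)=-\frac{m-1}{2m}\Psi(0)\omega$, and \eqref{eq:virial0} gives
$-\rho'(0)=3\omega^2\int S\zeta_0^2+\eta^2\int S\Psi^2$.
\end{proof}

If $m>1/2$, the zeros of $D(\cdot,\eta)$ near $0$ are therefore
\begin{equation}\label{eq:lambda}
\lambda_\pm(\eta)=\pm is\eta-(m-1)d\,\eta^2+O(\eta^3)\,,\qquad
s^2=\frac{4m^2}{2m-1}=\frac{2P_0}{P_1}\,,\quad d>0\,.
\end{equation}

\section{Proof of Theorem~\ref{thm:spec}}\label{sec:thm1}
The main step is the following.

\begin{proposition}\label{prop:neutral}
If $1\le m\le2$, then $D(i\omega,\eta)\ne0$ for all real
$(\omega,\eta)\ne(0,0)$.
\end{proposition}

By symmetry we may take $\omega,\eta\ge0$. In the lemmas below we assume that
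$1\le m\le2$, $h(0)=1$ and $D(i\omega,\eta)=0$. By \eqref{eq:virial0} and
\eqref{eq:factor} we have $J'(0)=0$. Hence there is a real number $\gamma$ with
\begin{equation}\label{eq:bc}
h''(0)=-\gamma\,,\qquad\eta^2\psi(0)=\gamma h'(0)+\frac{i\omega}2\,.
\end{equation}
We shall derive incompatible bounds on $\omega$ and $\eta$.

\subsection{Lower bounds on the frequency}
\begin{lemma}\label{lem:I}
We have $\omega^2\ge\frac13(11m-5)\eta^2$.
\end{lemma}
\begin{proof}
We may assume $\eta>0$. Let $E=\cosh x$, $a=2\sinh x$ and $k=E(S+2mT^2)$.
Multiply \eqref{eq:zeta} by $(a'-k)\bar\zeta+a\bar\zeta'$, take the real part
and integrate by parts, using
$$\Re(i\bar\zeta h)=J\,,\quad\Re(\bar\zeta h)=-\tfrac12\rho'-mT\rho\,,\quad
\Re(\bar\zeta\psi)=\rho-\tfrac12(|\psi|^2)''-\tfrac m2T(|\psi|^2)'\,.$$
Since $mTa-k=-ES$, we obtain
\begin{multline*}
-\Re\bigl(\bar\zeta\zeta'+\eta^2\bar\psi h\bigr)(0)\\
=\int E\bigl\{(3-S)|\zeta'|^2+B_0|\zeta|^2-\omega SJ
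+\eta^2(1+S)\rho+\eta^2B_1|\psi|^2\bigr\}\,,
\end{multline*}
where
\begin{align*}
B_0&=m^2-1+\bigl(3m^2-\tfrac m2-\tfrac{11}2\bigr)S+(5+2m-4m^2)S^2\,,\\
B_1&=m(m-1)-\tfrac12(m+1)(2m-1)(2S^2-S)\,.
\end{align*}
By \eqref{eq:bc} and \eqref{eq:virial0}, the left side equals
$-\frac m2\rho'(0)=\frac m2\int ES^{3/2}(3|\zeta|^2+\eta^2|\psi|^2)$.

We now apply twice the inequality
$\int A|Y'|^2\ge\int((A\theta)'-A\theta^2)|Y|^2$. It holds for $A\ge0$ and
$\theta(0)=0$ because $\int A|Y'+\theta Y|^2\ge0$. Note that $(ET)'=E$ and
$(ETS)'=E(2S^2-S)$.

First take $Y=\zeta$, $A=E(3-S)$ and $\theta=\theta_0T$ with
$\theta_0=(3m+2)/5$. Then the terms quadratic in $\zeta$ are bounded below by
$\int EB_2|\zeta|^2$, where
$$B_2=B_0-\tfrac32mS^{3/2}+\theta_0(3+S-2S^2)-\theta_0^2(3-S)(1-S)\,.$$
As a function of $S\in[0,1]$, $B_2$ is concave. It equals
$(m-1)(7-2m)/25\ge0$ at $S=0$ and $(12m-7)/10$ at $S=1$. Thus
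$B_2\ge\frac{12m-7}{10}S$.

Next take $Y=\psi$, $A=EA_1$ and $\theta=Tl/A_1$, where
$$l=m+(m-\tfrac12)S\,,\qquad A_1=\frac{l^2}{m^2+(2m^2-\frac34m)S}\,.$$
This gives
$$\int EA_1\rho\ge\int E\bigl(\tfrac m4(S+S^2)-B_1\bigr)|\psi|^2
\ge\int E\bigl(\tfrac m2S^{3/2}-B_1\bigr)|\psi|^2\,.$$
The function $A_1$ is convex in $S$, and its values at $S=0$ and $S=1$ show
that $A_1\le1+\frac{m-1}{3m}S$. Since $|J|\le|\zeta||h|$, we arrive at
$$0\ge\int ES\Bigl\{\frac{12m-7}{10}|\zeta|^2-\omega|\zeta||h|
+\frac{2m+1}{3m}\eta^2|h|^2\Bigr\}\,.$$
So the quadratic form in braces is not positive definite, and
$$\frac{\omega^2}{\eta^2}\ge\frac{2(12m-7)(2m+1)}{15m}
=\frac{11m-5}3+\frac{7(m-1)(2-m)}{15m}\,.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:III}
Let $n=3m+2$. Then $\omega^2\ge\frac{12}5n(\eta^2-4m)$ and $\eta^2\le17m$.
\end{lemma}
\begin{proof}
Take $a=T^2/2$ in \eqref{eq:weight}. Then
$$(aU)'-a'''=ST\bigl\{6-3m+\bigl(2(m+1)(m+2)-12\bigr)T^2\bigr\}\ge0\,,$$
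so $3\int ST|h'|^2\le1$. Hence $\int U'|h'|^2\le\frac23(m+1)(m+2)\le4m$.

In the rest of the proof all functions are evaluated at $x=0$, where $U=-n$.
Let $n_1=n-2\gamma$. By \eqref{eq:rho}, \eqref{eq:flux} and \eqref{eq:bc},
\begin{equation}\label{eq:alg}
|h'|^2+\eta^2|\psi|^2\le n_1\,,\qquad
\gamma^2+n_1|h'|^2+\eta^2-\omega J\le4m\,.
\end{equation}
We have $\omega J\le\frac{5\omega^2}{12n}+\frac35n|h'|^2$. So the first claim
follows if $\gamma^2+(n_1-\frac35n)|h'|^2\ge0$. This is clear if
$n_1\ge\frac35n$. Otherwise $|h'|^2\le n_1$ bounds the expression below by
$\frac54n_1^2-\frac{11}{10}nn_1+\frac14n^2\ge0$.

By \eqref{eq:bc} and \eqref{eq:alg} we also have $\omega=2\eta^2K+2\gamma J$
and $n_1\ge J^2+\eta^2K^2$. Inserting these into the second inequality of
\eqref{eq:alg} gives
$$(J^2-\gamma)^2+\eta^2(1-KJ)^2\le4m\,.$$
Since $2\sqrt3\,\eta KJ\le3J^2+\eta^2K^2\le n+2(J^2-\gamma)$, it follows that
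$$\eta\le\eta(1-KJ)+\frac{J^2-\gamma}{\sqrt3}+\frac n{2\sqrt3}
\le\frac{8\sqrt m+n}{2\sqrt3}\le\frac{7m+6}{2\sqrt3}\le\sqrt{17m}\,.\qedhere$$
\end{proof}

\subsection{An upper bound on the frequency}
To use $J'(0)=0$, we write $J'(0)$ as a weighted integral. Define $Z$, $W_1$,
$a$ and $W$ on $[0,\infty)$ by
$$LZ=0\,,\qquad W_1'-2mTW_1=Z\,,\qquad\mR a=W_1\,,\qquad W=a'\,,$$
with $Z(0)=1$ and $Z'(0)=W_1(0)=a(0)=a'(0)=0$. These functions are
$O(e^{2mx})$, so all the integrals below converge.

\begin{claim}\label{cl:W}
For $x>0$ we have $W>0$ and $W'+mTW\ge2\Lambda W$, where
$$\Lambda=mT+\frac ST\Bigl(1-\frac{m+2}6T^2\Bigr)\,.$$
Moreover, let $\beta=T^2-2S/m$ and $\Lambda_0=(5m+1)/6$. Then
\begin{equation}\label{eq:Lambda}
\Lambda\ge\tfrac12\Lambda_0\bigl(1+\max(1,\beta^2)\bigr)\,.
\end{equation}
\end{claim}
\begin{proof}
Let $U_1=U+4mS$. The equation $LZ=0$ is equivalent to
$$(\pd_x-2mT)(W_1''-U_1W_1)=2(3m+2)(m-1)STW_1\,,$$
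and $W_1'(0)=1$, $W_1''(0)=0$. As long as $W_1>0$, we therefore have
$W_1''\ge U_1W_1\ge-2SW_1$, that is, $(TW_1'-SW_1)'\ge0$. Hence $W_1/T$ is
positive and nondecreasing on $(0,\infty)$.

Since $\mR a=(\varphi T)^{-1}(\varphi T^2(a/T)')'$, solving $\mR a=W_1$ from
$x=0$ preserves order, and $a,W>0$. Fix $x$ and let $k=W_1(x)/T(x)$. On $[0,x]$,
$$\mR a\le kT\,,\qquad\mR(T^3/S)=T\bigl(2m+2+(4-2m)/S\bigr)\ge6T\,,$$
so $a\le kT^3/(6S)$. Also $(\varphi W)'\le k\varphi T$ on $[0,x]$, so
$W\le k(\varphi^{-1}-1)/m\le kT^2/(2S)$. At the point $x$ we conclude that
$$W'-mTW=W_1-(m+2)Sa\ge kT\Bigl(1-\frac{m+2}6T^2\Bigr)\ge2(\Lambda-mT)W\,.$$

It remains to prove \eqref{eq:Lambda}. Both $\Lambda$ and $\Lambda_0$ are affine
in $m$. For $m=1$ we have $\Lambda-1=(1-T)(2-T^2-T^3)/(2T)\ge0$. For $m=2$, the
inequality of arithmetic and geometric means gives
$$\Lambda=\Bigl(\frac1{4T}+\frac T3\Bigr)+\Bigl(\frac3{4T}+\frac{2T^3}3\Bigr)
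\ge3^{-1/2}+4\cdot96^{-1/4}>\frac{11}6\,.$$
Thus $\Lambda\ge\Lambda_0$. If $|\beta|>1$, then $\beta<0$ and
$m<m|\beta|\le k_1:=2-3T^2\le2$. In that case $T^2<1/3$, and since
$\Lambda_0\le m$,
$$\tfrac12\Lambda_0(1+\beta^2)\le\tfrac12(1+k_1^2)\le\tfrac54k_1
\le\frac1T-\frac T2\le\Lambda\,.$$
In the third step we used $1/T+\frac{15}4T^2\ge3(15/16)^{1/3}>2.9$.
\end{proof}

\begin{lemma}\label{lem:II}
We have $\eta>0$ and $\Lambda_0^2\omega^2\le\eta^2(m^4+\eta^2/5)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:I}, $\omega>0$. Let $Y$ be $\rho$ or $K$, and let
$Y_1=-(Y'+2mTY)$. Integrating by parts, we get
$\int ZY=\int W_1Y_1=\int W\,\mathcal TY$, where
\begin{align*}
\mathcal TY&=-Y_1'-mTY_1+(m+2)\int_x^\infty SY_1\\
&=Y''-UY-\int_x^\infty U'Y+3mT(Y'+mTY)\,.
\end{align*}
By \eqref{eq:rho} and \eqref{eq:K},
$$\mathcal T\rho=3|\zeta|^2+\eta^2|\psi|^2\,,\qquad
\mathcal TK=2\Im(\bar h\zeta)+\frac\omega2|\psi|^2+3mT\Im(\bar\psi\zeta)\,.$$
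By \eqref{eq:J}, $-J'(0)=\int Z(\frac32\omega\rho-2\eta^2K)$. Put
$\tau=\eta^2/\omega$ and $k=h+\frac32mT\psi$. Then $J'(0)=0$ becomes
\begin{equation}\label{eq:target}
\int W\Bigl(\frac92|\zeta|^2+\frac12\eta^2|\psi|^2\Bigr)
=4\tau\int W\,\Im(\bar k\zeta)\,.
\end{equation}
The left side is positive, so $\eta>0$.

We have $\zeta+\frac34m^2\beta\psi=-k'+\frac m2Tk$. Hence Claim~\ref{cl:W} gives
$$\int W\,\Re\bigl(\bar k(\zeta+\tfrac34m^2\beta\psi)\bigr)
=\frac12\int(W'+mTW)|k|^2\ge\int W\Lambda|k|^2\,.$$
For any $\nu>0$, the right side of \eqref{eq:target} is therefore at most
\begin{multline*}
\int W\Bigl\{2\Re\Bigl(\bar k\bigl((\nu-2i\tau)\zeta
+\tfrac34\nu m^2\beta\psi\bigr)\Bigr)-2\nu\Lambda|k|^2\Bigr\}\\
\le\int\frac W\Lambda\Bigl(\frac{4\tau^2}{9\nu}+\frac\nu9
+\frac{9\nu m^4\beta^2}{16\eta^2}\Bigr)
\Bigl(\frac92|\zeta|^2+\frac12\eta^2|\psi|^2\Bigr)\,.
\end{multline*}
Here we maximized in $k$ and used the Schwarz inequality. Now choose
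$$\Lambda_1^2=\frac{\eta^2}{\omega^2}\Bigl(m^4+\frac{16}{81}\eta^2\Bigr)\,,
\qquad\nu=\frac{8\tau^2}{9\Lambda_1}\,.$$
Then $\frac{4\tau^2}{9\nu}=\frac\nu9+\frac{9\nu m^4}{16\eta^2}=\frac12\Lambda_1$.
By \eqref{eq:Lambda}, the first factor in parentheses is at most
$\Lambda\Lambda_1/\Lambda_0$. So \eqref{eq:target} forces
$\Lambda_1\ge\Lambda_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:neutral}]
Let $j=m-1\in[0,1]$. By Lemmas~\ref{lem:I} and \ref{lem:II},
$$\frac{\eta^2}5\ge\frac{11m-5}3\Lambda_0^2-m^4
=1+3j+\frac32j^2-\frac{157}{108}j^3-j^4\ge2m-1\,.$$
Thus $10m-5\le\eta^2\le17m$ by Lemma~\ref{lem:III}. Since
$n\Lambda_0^2=(5+3j)(1+\frac56j)^2\ge5m^2$, Lemmas~\ref{lem:III} and
\ref{lem:II} give
\begin{equation}\label{eq:last}
12m^2\Bigl(1-\frac{4m}{\eta^2}\Bigr)\le m^4+\frac{\eta^2}5\,.
\end{equation}
At $\eta^2=10m-5$, the left side is at least
$\frac45m^2(4m-1)>m^4+m^2\ge m^4+2m-1$. At $\eta^2=17m$, it exceeds
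$9m^2>m^4+\frac{17}5m$. So \eqref{eq:last} fails at both endpoints. Its left
side is concave in $\eta^2$, so it fails on the whole interval. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
Let $1\le m\le2$. By Proposition~\ref{prop:neutral} and \eqref{eq:compact}, the
number of zeros of $D(\cdot,\eta)$ in $\{\Re\lambda\ge0\}$ is independent of
$\eta>0$, and it vanishes for large $\eta$. For $\eta=0$, Hurwitz's theorem
excludes zeros with $\Re\lambda>0$, and Proposition~\ref{prop:neutral} excludes
nonzero imaginary ones. This proves (1).

Let $m<1$ and let $\eta\ne0$ be small. If $m>1/2$, then $\Re\lambda_\pm>0$ by
\eqref{eq:lambda}. By Lemma~\ref{lem:long}, there is a zero
$\lambda\sim2m(1-2m)^{-1/2}|\eta|$ if $m<1/2$, and a zero
$\lambda\sim e^{i\pi/3}(2P_0\eta^2/d_1)^{1/3}$ if $m=1/2$. When
$\Re\lambda>0$, the equation $\lambda_0(\mu)=\lambda$ has no root with
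$-m\le\Re\mu\le0$, so the eigenfunction decays at both ends.
\end{proof}

\section{Semigroup estimates}\label{sec:semigroup}
From now on $1<m\le2$, $\alpha=1/20$ and $\dot\varphi=\dot\varphi_{c_0}$. Recall
that $L\dot\varphi=-\varphi$ and $\la\dot\varphi,\varphi\ra=P_1>0$. Let
$\mathcal X=L^2_\alpha\times\C^2$ and
$\mathcal Y=e^{-\alpha x}H^{-7/4}(\R)\times\C^2$. For $|\eta|\le1$ and
$\bV=(V,c,b)\in\mathcal X$, put
$$\mG(\eta)\bV=\begin{pmatrix}
\mL(\eta)V+\eta^2c\,\pd_x^{-1}\dot\varphi+i\eta b\varphi
-\la V,\varphi'\ra\varphi'-\la V,\varphi\ra\dot\varphi\\
\la V,\varphi\ra\\ i\eta(c-\la V,\varphi'\ra)\end{pmatrix}.$$
For $|\eta|>1$ we set $c=b=0$ and $\mG(\eta)=\mL(\eta)$. This is the
linearization of the system derived in Section~\ref{sec:decomp}. Let
$\mH(\cdot,\cdot)$ be the real symmetric bilinear form associated with
$$\mH(\bV)=\tfrac12P_1|c|^2+P_0|b|^2+\Re\bigl(\bar c\la V,\varphi\ra\bigr)\,.$$

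\begin{proposition}\label{prop:semigroup}
There is a constant $C_0$, and for every $R\ge1$ a constant $C_R$, such that if
$|\eta|\le R$ and $\pd_t\bV=\mG(\eta)\bV+\bF$ on $[0,t_1]$, then
\begin{multline*}
\int_0^{t_1}\bigl(\|V\|_{L^2_\alpha}^2+\eta^2|c|^2+\eta^2|b|^2\bigr)dt\\
\le C_R\Bigl(\|\bV(0)\|_{\mathcal X}^2+\int_0^{t_1}\|\bF\|_{\mathcal Y}^2\,dt\Bigr)
+C_0\int_0^{t_1}\mH(\bV,\bF)\,dt\,.
\end{multline*}
\end{proposition}
\begin{proof}
By \eqref{eq:symbol}, $e^{t\mL_0(\eta)}$ decays exponentially on $L^2_\alpha$
and gains $k$ derivatives at the cost of a factor $t^{-k/2}$. The operator
$\mG(\eta)$ differs from $\operatorname{diag}(\mL_0(\eta),-1,-1)$ by
$-(m+1)(m+2)\pd_x(S\,\cdot)$ and by an operator of finite rank. By Duhamel's
formula, $e^{t\mG(\eta)}$ maps $\mathcal Y$ to $\mathcal X$ with norm
$O(t^{-7/8})$ for $t\le1$. It is also a compact perturbation of an
exponentially decaying semigroup. Such a semigroup decays exponentially on the
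spectral complement of its finitely many eigenvalues with $\Re\lambda\ge0$
(\cite[Section~V.3]{EN}). On each of $\{|\eta|\le1\}$ and $\{|\eta|\ge1\}$ the
generator depends on $\eta$ through a bounded polynomial perturbation, so such
decay estimates are locally uniform in $\eta$.

Let $0<|\eta|\le1$. Put $X=b/(i\eta)$ and $V_1=V+c\dot\varphi-X\varphi'$. The
homogeneous equation becomes
$$\pd_tV_1=\mL(\eta)V_1\,,\quad\pd_tc=\la V_1,\varphi\ra-P_1c\,,\quad
\pd_tX=c-\la V_1,\varphi'\ra-\|\varphi'\|^2X\,.$$
So the spectrum of $\mG(\eta)$ consists of that of $\mL(\eta)$ and two fixed
negative numbers. For any $\eta_0>0$, Theorem~\ref{thm:spec} and Young's
inequality now bound $\int\|\bV\|_{\mathcal X}^2\,dt$ by the data when
$\eta_0\le|\eta|\le R$. This proves the proposition for such $\eta$, since then
$\int|\mH(\bV,\bF)|\,dt$ is also bounded by the data.

At $\eta=0$ the equation for $V$ decouples. We claim that it has no eigenvalue
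with $\Re\lambda\ge0$. Pairing the eigenvalue equation with $\varphi$ gives
$\la V,\varphi\ra=0$. Hence $\lambda V=\pd_xLV-\theta\varphi'$ with
$\theta=\la V,\varphi'\ra$. If $\lambda\ne0$, then $V+\theta\varphi'/\lambda=0$
by Theorem~\ref{thm:spec}, so $(\lambda+\|\varphi'\|^2)V=0$. If $\lambda=0$,
then $V+\theta\dot\varphi\in\C\varphi'$, and $\la V,\varphi\ra=0$ forces
$\theta=0$ and $V=0$. This proves the claim.

Thus $0$ is a semisimple double eigenvalue of $\mG(0)$, with spectral projection
$\Pi\bV=(0,c+\la V,\varphi\ra/P_1,b)$. On the range of $\Pi$, the operator
$\Pi\,\pd_\eta\mG(0)$ maps $(c,b)$ to $i(s^2b,c)$. It has simple eigenvalues
$\pm is$, with eigenvectors $e_\pm$ that we can take to be $\mH$-orthonormal.
By analytic perturbation theory, for small $\eta$ the operator $\mG(\eta)$ has
eigenvectors $e_\pm(\eta)=e_\pm+O(\eta)$, whose eigenprojections are analytic in
$\eta$. The eigenvalues are those in \eqref{eq:lambda}.

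Write $\bV=\sum_\pm A_\pm e_\pm(\eta)+\bV_s$ and
$\bF=\sum_\pm F_\pm e_\pm(\eta)+\bF_s$ accordingly. Then
$\int\|\bV_s\|_{\mathcal X}^2\,dt$ is bounded by the data. Since $m>1$,
$$\frac{d}{dt}|A_\pm|^2+(m-1)d\,\eta^2|A_\pm|^2\le2\Re(\bar A_\pm F_\pm)\,.$$
We have $\mH(e,\bF)=\mH(e,\Pi\bF)$ for every $e$ in the range of $\Pi$. With
$\Theta=|\eta|(|A_+|+|A_-|)+\|\bV_s\|_{\mathcal X}$, it follows that
$$\sum_\pm\Re(\bar A_\pm F_\pm)=\mH(\bV,\bF)+O(\Theta\|\bF\|_{\mathcal Y})\,,
\qquad\|V\|_{L^2_\alpha}+|\eta|(|c|+|b|)\lesssim\Theta\,.$$
Integrating in $t$ and absorbing the error term completes the proof.
\end{proof}

\section{Decomposition and modulation equations}\label{sec:decomp}
Let $u$ be a solution on $[0,t_1]$, and let $\mP$ be the Fourier projection onto
$|\eta|\le1$ in $L^2(\R_y)$. We write
$$u=\varphi_{c(t,y)}(z)+v(t,z,y)\,,\quad z=x-X(t,y)\,,\quad
\tc=c-c_0\,,\quad b=X_y\,.$$
Instead of imposing orthogonality conditions, we define $c$ and $X$ by
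\begin{equation}\label{eq:ode}
c_t=\mP\la v,\varphi\ra\,,\quad X_t=c+\mP\bigl(b^2-\la v,\varphi'\ra\bigr)\,,
\quad c(0)=c_0\,,\quad X(0)=0\,.
\end{equation}
This is an ODE for $(\tc,X-c_0t)\in(\mP L^2)^2$. Its right side is locally
Lipschitz while $\|\tc\|$ is small, and it is continuous in $t$ by
\eqref{eq:system}. Note that the $L^2$-norm controls all Sobolev norms on
$\mP L^2$.

Put $g=w+bu$ and
$$r=X_t-c-b^2=-\mP\la v,\varphi'\ra-(1-\mP)b^2\,.$$
In the variables $(t,z,y)$, the system \eqref{eq:system} becomes
\begin{gather}
\label{eq:v}
v_t=(c+r)v_z-v_{zzz}-\pd_z\bigl(f'(\varphi_c)v+N\bigr)-g_y+\ell+b_yv+2bv_y\,,\\
\label{eq:g}
g_z=v_y+c_y\dot\varphi_c\,,
\end{gather}
where $N=N(\varphi_c,v)$ and
$\ell=r\varphi_c'-(c_t-2bc_y)\dot\varphi_c+b_y\varphi_c$. We also put
$G=G(\varphi_c,v)$. By (F),
$$|N|\lesssim v^2+|v|^{7/3}\,,\qquad
|G|\lesssim\varphi_cv^2+|v|^3+|v|^{10/3}\,.$$

Formally, multiplying \eqref{eq:v} by $2a(z)v$ and using \eqref{eq:g} gives
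equality in
\begin{multline}\label{eq:LEIv}
\Bigl[\int av^2\Bigr]_0^t
+\int_0^t\!\!\int\bigl\{a'\bigl(3v_z^2+g^2+(c+r)v^2\bigr)-a'''v^2\bigr\}\\
\le2\int_0^t\!\!\int\bigl\{a'G-a\varphi_c'N+av\ell-agc_y\dot\varphi_c\bigr\}\,.
\end{multline}
The inequality holds for our solutions and for every $a$ allowed in
\eqref{eq:LEI}. Indeed, $\tu-v=\varphi_c(z)-\Phi$ is $C^1$ in $t$, smooth and
square integrable in $(x,y)$, and exponentially decaying in $x$. So
$\chi(\tu-v)$ is an admissible test function in \eqref{eq:system}, and
$\frac d{dt}\int\chi(\tu^2-v^2)$ is given by the same formula as for smooth
solutions. Thus \eqref{eq:LEIv} has the same defect as \eqref{eq:LEI}.

Testing \eqref{eq:v} with $\varphi_c$ and putting $\theta=\la v,\varphi_c\ra$,
we obtain the modulation equations
\begin{equation}\label{eq:mod}
\begin{split}
\pd_t\bigl(P(c)+\theta\bigr)
&=\pd_y\bigl(2bP(c)+2b\theta-\la g,\varphi_c\ra\bigr)+\mathfrak q\,,\\
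b_t&=\pd_y(c+b^2+r)\,,
\end{split}
\end{equation}
where
$$\mathfrak q=(c_t-2bc_y)\la v,\dot\varphi_c\ra+c_y\la g,\dot\varphi_c\ra
-r\la v,\varphi_c'\ra-b_y\theta+\la N,\varphi_c'\ra\,.$$

\section{A priori estimates}\label{sec:apriori}
For a large number $A$, let
$$\fw(z)=\frac{e^{\alpha z}}{1+e^{2\alpha(z-2A)}}\,,\qquad
\sigma(z)=\sech2\alpha z\,.$$
Then $\frac12e^{-\alpha|z|}\le\fw\le e^{\alpha z}$ on $\R$, and
$\fw\ge\frac12e^{\alpha z}$ for $z\le2A$. Define
\begin{gather*}
\mD(t)^2=\int_{\R^2}\fw^2(v^2+v_z^2+g^2)\,dzdy+\|c_y\|^2+\|b_y\|^2\,,\\
\bM(t)^2=\sup_{t'\le t}\bigl(\|\tc(t')\|^2+\|b(t')\|^2\bigr)
+\int_0^t\mD^2\,dt'\,.
\end{gather*}
In this section we assume that \eqref{eq:ode} has a solution on $[0,t_1]$ and
that $\eps\le\delta$ and $\bM(t_1)\le\delta$ for a small $\delta$. We write
$I=\eps^2+\int_0^{t_1}\mD^2\,dt$. Constants without subscripts do not depend on
$A$, $R$, $\delta$ or $t_1$. The functions $\varphi_c$, $f'(\varphi_c)$ and
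their derivatives in $z$ and $c$ are $O(e^{-|z|/2})$, and
\begin{equation}\label{eq:r}
\|c_t\|+\|r\|_{H^1}\lesssim\|\sigma v\|+\delta\|b_y\|\lesssim\mD\,,\qquad
\|b_t\|\lesssim\mD\,.
\end{equation}

We use the following form of the anisotropic Sobolev inequality (compare
\cite[Claim~5.1]{MT}).
\begin{claim}\label{cl:sob}
If $|\nabla\varpi|\le\varpi$ and $v_y=g_z+k$, then
$$\int\varpi^2|v|^{10/3}\lesssim\|v\|^{4/3}\int\varpi^2(v^2+v_z^2+g^2+k^2)\,.$$
\end{claim}
\begin{proof}
Let $V=\varpi v$, and let $B$ be the integral on the right. Writing
$V_y=(\varpi g)_z+\varpi_yv-\varpi_zg+\varpi k$, we get
$\sup_y\int V^2dz\lesssim B$. Since
$\int V^6dz\le(\int V^2dz)^2\int V_z^2dz$, it follows that
$\|V\|_{L^6}^2\lesssim B$. Now apply H\"older's inequality.
\end{proof}

\subsection{$L^2$ bound and entropy identity}
Put $\xi=\tc+b^2$ and
\begin{gather*}
\mE(t)=\int_\R\Bigl(P(c)b^2+\int_{c_0}^c(c'-c_0)P'(c')\,dc'+\xi\theta\Bigr)dy\,,\\
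\mQ(v,g)=\int_\R\Bigl((\mP\la v,\varphi\ra)^2+c_y\la g,\varphi\ra
+2P_0b_y\la v,\varphi'\ra\Bigr)dy\,.
\end{gather*}

\begin{lemma}\label{lem:L2}
For $t\le t_1$,
$$\|v\|^2+\|\tc\|^2+\|b\|^2\lesssim I\,,\qquad
\Bigl|\mE(t)-\int_0^t\mQ(v,g)\,dt'\Bigr|\lesssim\delta I\,.$$
\end{lemma}
\begin{proof}
Take $a=1$ in \eqref{eq:LEIv}. By \eqref{eq:r} and Claim~\ref{cl:sob},
$$\|v(t)\|^2\le\eps^2+C\int_0^t(1+\|v\|^2)\mD^2\,dt'\,.$$
Gronwall's inequality gives $\|v\|^2\lesssim I\lesssim\delta^2$. By
Claim~\ref{cl:sob} and interpolation, we now have
\begin{equation}\label{eq:small}
\int\fw^2(|v|^3+|v|^{10/3})\lesssim\delta\mD^2\,,\qquad
\int\fw|N|\lesssim\delta\mD\,.
\end{equation}
In particular $\|\mathfrak q\|_{L^1}\lesssim\mD^2$.

When we differentiate $\mE$ using \eqref{eq:mod}, the terms $\xi(2bP)_y$ and
$2bP\xi_y$ add up to a total derivative. What remains is
\begin{align*}
\frac{d\mE}{dt}&=\int_\R\Bigl(\xi_t\theta
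+\xi_y\bigl(\la g,\varphi_c\ra-2b\theta\bigr)-(2bP)_yr+\xi\mathfrak q\Bigr)dy\\
&=\mQ(v,g)+O(\delta\mD^2)\,.
\end{align*}
The lemma follows, since $\mE(0)=0$, $|\mQ|\lesssim\mD^2$ and
$\|\tc\|^2+\|b\|^2\lesssim\mE+C\|v\|^2$.
\end{proof}

\subsection{Virial estimate}
Let $I_0=\int_0^{t_1}(\|\sigma v\|^2+\|c_y\|^2+\|b_y\|^2)\,dt$.

\begin{lemma}\label{lem:virial}
If $\delta$ is small, then $I\le C_A\eps^2+CI_0$.
\end{lemma}
\begin{proof}
Take $a=\int_{-\infty}^z\fw^2$ in \eqref{eq:LEIv}. We have $a\le C_A$,
$a\le Ce^{2\alpha z}$ and $|a'''|\le4\alpha^2a'$. Since
$\|\tc\|_{L^\infty}+\|r\|_{L^\infty}\lesssim\delta$, the integrand on the left
is at least $\frac12\fw^2(v^2+v_z^2+g^2)$. By \eqref{eq:r} and
\eqref{eq:small}, the integral over $\R^2$ on the right is at most
$$C\bigl(\|\sigma v\|^2+\|c_y\|^2+\|b_y\|^2+\|\fw g\|\|c_y\|+\delta\mD^2\bigr)\,.$$
The terms containing $\|\fw g\|$ and $\delta\mD^2$ can be absorbed.
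\end{proof}

\subsection{Bounds near the crest}
\begin{lemma}\label{lem:local}
For every $R\ge1$,
$$I_0\le C_{A,R}\eps^2+\bigl(CR^{-1}+C_R(A^{-1}+\delta)\bigr)I\,.$$
\end{lemma}
\begin{proof}
Let a hat denote the Fourier transform in $y$. Multiplying the transform of
\eqref{eq:g} by $\sigma^2\bar{\hat v}$ and integrating by parts in $z$, we get
\begin{equation}\label{eq:high}
\int_{|\eta|>R}\|\sigma\hat v\|^2\,d\eta\lesssim R^{-1}\mD^2\,.
\end{equation}

For $|\eta|\le R$ we localize in $z$. Let $\chi_A(z)=\chi_1(z/A)$, where
$\chi_1$ is smooth, $\chi_1=1$ on $(-\infty,1]$ and $\chi_1=0$ on $[2,\infty)$.
Put $V=\chi_Av$, $g_0=\pd_z^{-1}(V+\tc\dot\varphi)_y$ and $\delta_1=A^{-1}+\delta$.
By \eqref{eq:g},
$\chi_Ag-g_0=\pd_z^{-1}(\chi_A'g+c_y(\chi_A\dot\varphi_c-\dot\varphi))$. Hence
\begin{equation}\label{eq:cut}
\|\sigma(v-V)\|+\|e^{\alpha z}(\chi_Ag-g_0)\|\lesssim\delta_1\mD\,.
\end{equation}

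Let $\bV$ be the transform of $(V,\tc,b)$. By \eqref{eq:ode} and \eqref{eq:v},
it solves $\pd_t\bV=\mG(\eta)\bV+\bF$, where $\bF$ consists of four kinds of
terms.
\begin{enumerate}
\item The term $\pd_y(g_0-\chi_Ag)$, which is bounded by \eqref{eq:cut}.
\item Commutators with $\chi_A$, and terms containing $1-\chi_A$ together with
an exponentially decaying factor. Each has a factor $O(A^{-1})$.
\item Terms that are linear in $v$, $c_t$, $r$, $c_y$ or $b_y$ and have an extra
factor $\tc$, $b$, $b_y$ or $r$, which is $O(\delta)$ in $L^\infty$. Here we
write $bv_y=(bv)_y-b_yv$ and use $\|(1-\mP)b^2\|\le\|2bb_y\|$.
\item The term $\chi_A\pd_zN$. It is bounded by \eqref{eq:small}, because
$L^1(\R)\subset H^{-3/4}(\R)$ and $\|\fw\hat N\|_{L^1_z}\lesssim\int\fw|N|$ for
every $\eta$.
\end{enumerate}
Therefore $\int_{|\eta|\le R}\|\bF\|_{\mathcal Y}^2\,d\eta\le C_R\delta_1^2\mD^2$.
We also have $\int\|\bV(0)\|_{\mathcal X}^2\,d\eta\le C_A\eps^2$.

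Now integrate Proposition~\ref{prop:semigroup} over $|\eta|\le R$. In view of
\eqref{eq:high} and \eqref{eq:cut}, it remains to bound the term containing
$\mH(\bV,\bF)$, which vanishes for $|\eta|>1$. The definition of $\mG(\eta)$
gives $2\int_{-1}^1\mH(\bV,\mG(\eta)\bV)\,d\eta=\mQ(V,g_0)$. Since
$\mH(\bV(0))=0$, it follows that
$$2\int_0^{t_1}\!\!\int_{-1}^1\mH(\bV,\bF)\,d\eta dt
=\int_{-1}^1\mH(\bV(t_1))\,d\eta-\int_0^{t_1}\mQ(V,g_0)\,dt\,.$$
The form $\mH$ is the quadratic part of $\mE$. By \eqref{eq:cut} and the first
bound of Lemma~\ref{lem:L2}, the right side thus equals
$\mE(t_1)-\int_0^{t_1}\mQ(v,g)\,dt+O(\delta_1I)$. By the second bound of
Lemma~\ref{lem:L2}, this is $O(\delta_1I)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:thm2}
We choose first $R$ large, then $A$ large and then $\delta$ small.
Lemmas~\ref{lem:virial} and \ref{lem:local} then give $I\le C_1\eps^2$. By
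Lemma~\ref{lem:L2}, the assumptions $\eps\le\delta$ and $\bM(t_1)\le\delta$
imply
\begin{equation}\label{eq:boot}
\bM(t_1)+\sup_{t\le t_1}\|v(t)\|\le C_2\eps\,,
\end{equation}
where $C_2\ge1$ is independent of $t_1$. Let $\eps_0=\delta/(2C_2)$.

The function $\bM$ is continuous and $\bM(0)=0$. While \eqref{eq:boot} holds,
\eqref{eq:ode} gives $\|X-c_0t\|\lesssim\eps t$, so the solution of
\eqref{eq:ode} can be continued. Hence \eqref{eq:boot} holds on the whole
interval on which $u$ is defined. This proves \eqref{eq:OS} and \eqref{eq:AS}.

It also follows that $\|\tu(t)\|\lesssim\eps(1+t)$. Solutions on adjacent time
intervals concatenate to a solution, because the inequalities \eqref{eq:LEI}
add up. So Proposition~\ref{prop:exist} below yields a global solution.

Finally, let $u$ be global. By \eqref{eq:r}, both $\|c_y\|^2+\|b_y\|^2$ and its
time derivative are $O(\mD^2)$, and hence integrable on $(0,\infty)$. Thus
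$\|c_y\|+\|b_y\|\to0$ as $t\to\infty$. Since
$\|k\|_{L^\infty}^2\le\|k\|\|k_y\|$, we conclude that $\tc$ and $b$ tend to $0$
uniformly in $y$. \qed

\appendix
\section{Local existence of solutions}\label{ap:exist}
We follow Kato's construction \cite{Ka} of weak solutions of the KdV equation.

\begin{proposition}\label{prop:exist}
Assume \textup{(F)}. For every $M>0$ there is $t_1>0$ such that every $u_0$ with
$\|u_0-\varphi_{c_0}\|\le M$ is the initial value of a solution on $[0,t_1]$.
\end{proposition}
\begin{proof}
Let $f_n\in C^1$ be equal to $f$ on $[-n,n]$ and affine outside. Consider
$$\tu_t+\tu_{xxx}+\pd_x^{-1}\tu_{yy}+\pd_x\bigl(f_n(\Phi+\tu)-f_n(\Phi)\bigr)
=n^{-1}\Delta\tu\,,$$
with data in $\pd_xH^\infty(\R^2)$ that converge to $u_0-\varphi_{c_0}$ in
$L^2$. Since $f_n$ is globally Lipschitz, the contraction principle gives a
global solution $\tu_n$. By parabolic regularity, $\tu_n$ and
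$\pd_x^{-1}\tu_n$ belong to $C_tH^1\cap L^2_tH^2$ on bounded time intervals.
With $w_n=\pd_x^{-1}\pd_y\tu_n$, we have equality in \eqref{eq:LEI} for $f_n$,
up to the additional integrand
$-\frac2n(\chi|\nabla\tu_n|^2+\tu_n\nabla\chi\cdot\nabla\tu_n)$ on the right.

Let $a=1+\tanh(x/4)$, and let $\chi$ be either $1+a(x)$ or $a(x-(R-|y|)_+)$. In
both cases $\chi|\Phi_x|\lesssim\chi_x\lesssim\chi$ for $t\le1$, uniformly in
$R$. We apply Claim~\ref{cl:sob} with $\varpi^2=\chi_x$ and interpolate. Since
$q+1<10/3$, Young's inequality gives
$$\frac d{dt}\int\chi\tu_n^2+\frac12\int\chi_x\bigl((\pd_x\tu_n)^2+w_n^2\bigr)
+\frac1n\int\chi|\nabla\tu_n|^2\le C(1+\|\tu_n\|)^C\int\chi\tu_n^2\,.$$
The first weight gives a time $t_1=t_1(M)$ and bounds, uniform in $n$, for
$\tu_n$ in $L^\infty_tL^2$ and for $n^{-1/2}\nabla\tu_n$ in $L^2_tL^2$. It also
bounds $\int_0^{t_1}\!\int|\Phi_xN|$. The weights $1+a(x-x_0)$ then bound
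$\pd_x\tu_n$ and $w_n$ in $L^2$, and $\tu_n$ in $L^{10/3}$, on the strips
$|x-x_0|<1$, uniformly in $x_0$. The second weight shows that on each strip the
mass of $\tu_n(t)$ in $|y|>R$ tends to $0$ as $R\to\infty$, uniformly in $n$
and $t$.

As in \eqref{eq:high}, the relation $\pd_y\tu_n=\pd_xw_n$ bounds $\tu_n$ in
$L^2_tH^{1/2}_{loc}$. The equation bounds $\pd_t\tu_n$ in
$L^{10/7}_tH^{-3}_{loc}$. By the Aubin--Lions lemma, a subsequence converges
strongly in $L^k$ on each strip for $2\le k<10/3$, and weakly in $L^2(\R^2)$ for
each $t$. We may also assume that $\pd_x\tu_n$ and $w_n$ converge weakly on each
strip. Then \eqref{eq:system} and the right side of \eqref{eq:LEI} pass to the
limit, and the left side of \eqref{eq:LEI} is weakly lower semicontinuous. The
additional term is at most $O(n^{-1/2})$. Hence the limit is a solution.
\end{proof}

\end{document}
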